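\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\rk}{\operatorname{rank}_{\mathbb{R}}}
\newcommand{\ark}{\operatorname{rank}_{\operatorname{a-hyp}}}

\title{Non-existence of compact Clifford-Klein forms of homogeneous spaces of exceptional Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

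\begin{document}
\maketitle

\begin{abstract}
We prove that a non-compact homogeneous space of an exceptional simple Lie group, with non-compact reductive isotropy group, has no compact Clifford-Klein form, standard or not. This establishes Kobayashi's conjecture for these groups. The main tool is a new obstruction: a compact form produces a Schubert variety which contains no two opposite flags and meets an open set of translates of a flag manifold of the isotropy group. We also prove that the pseudo-Riemannian hyperbolic spaces of signatures $(4,2)$ and $(8,6)$ have no compact forms.
\end{abstract}

\section{Introduction}
Let $G$ be a connected linear semisimple Lie group and $H\subset G$ a reductive subgroup. A \emph{compact Clifford-Klein form} of $G/H$ is a compact quotient $\Gamma\backslash G/H$, where $\Gamma\subset G$ is discrete and acts properly. It is \emph{standard} if $\Gamma$ is a co-compact lattice in a reductive subgroup which itself acts properly. Kobayashi conjectured that $G/H$ has a standard compact form whenever it has a compact form (see \cite{ky}).

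Boche\'nski, Jastrz\c ebski and Tralle \cite{bjt} showed, with the aid of a computer, that there are no standard compact forms when $G$ is exceptional and $H$, $G/H$ are non-compact. Standard forms were studied further in \cite{tojo}, \cite{bt2}. For arbitrary $\Gamma$ there are obstructions due to Kobayashi \cite{k1}, \cite{k2}, Benoist \cite{ben}, Margulis \cite{mar}, Morita \cite{mor}, Tholozan \cite{th}, Kassel and Tholozan \cite{kt}, and Kassel, Morita and Tholozan \cite{kmt}. They exclude many individual spaces of exceptional groups, and Li \cite{li} has recently excluded $G_{2(2)}/SU(1,2)$. Our main result removes the word ``standard'' from the theorem of \cite{bjt}.

\begin{theorem}\label{main}
Let $G$ be a connected linear simple Lie group of exceptional type, either a real form or a complex group. Let $H\subset G$ be a non-compact reductive subgroup with $G/H$ non-compact. Then $G/H$ has no compact Clifford-Klein form.
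\end{theorem}

Since a form with compact $H$ is standard, Kobayashi's conjecture holds for all reductive homogeneous spaces of exceptional simple groups. Our treatment of $G_{2(2)}$ gives a second result.

\begin{theorem}\label{hyp}
For even $q\geq2$ the space $\mathbf H^{q+2,q}=O(q+2,q+1)/(O(q+2,q)\times O(1))$ has no compact Clifford-Klein form.
\end{theorem}

The cases $q=2$ and $q=6$ are left open in \cite{kmt}, where the other cases are proved and $\mathbf H^{4,2}$ is singled out as a test question. Li's theorem is the case $q=2$, $\Gamma\subset G_{2(2)}$. We do not settle the conjecture for classical groups; for instance, $\mathbf H^{8,2}$ remains open.

The new obstruction is Theorem \ref{flags}. It forces $H$ to be large and restricts its centralizer. The few remaining subgroups are eliminated with the known obstructions and Dynkin's classification, without a computer. Several ideas are borrowed. The behaviour of the Cartan projection on transverse products goes back to Benoist \cite{ben}. Our sets without opposite flags are close to the slim thickenings of \cite{klp}. Automorphisms which send no chamber to an opposite one are studied by Parkinson and Van Maldeghem \cite{pv}, whose classification is more precise than the criterion proved in Proposition \ref{centr}. Proposition \ref{corank} follows the method of \cite{kt}. The counting in Section \ref{sec:hyp} is in the spirit of \cite{psw}.

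\section{Preliminaries}
Fix compatible Cartan decompositions $\g=\fk+\p$, $\h=\fk_h+\p_h$ and maximal abelian subspaces $\fa_h\subset\p_h$, $\fa\subset\p$ with $\fa_h\subset\fa$. Let $\Sigma\supset\Sigma^+$ be the restricted roots, $W$ the little Weyl group and $G=KAN$ the Iwasawa decomposition. Complexifications are denoted by $\g^c$, $G^c$. Passing to a finite cover, we take $G^c$ simply connected. Put
$$d(H)=\dim\p_h,\qquad n(H)=d(H)-\rk\h .$$
For semisimple $H$, the number $n(H)$ is the dimension of its minimal real flag manifold, that is, of $H$ modulo a minimal parabolic subgroup. It is at most the number of positive roots of $\h^c$. We call $\h$ \emph{inner} if $\h$ and $\fk_h$ have the same rank; then $-1$ lies in the little Weyl group of $\h$. The a-hyperbolic rank $\ark\g$ is the dimension of the fixed space of $-w_0$ in $\fa$, where $w_0\in W$ is the longest element.

\begin{theorem}\label{old}
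Let $G/H$ be non-compact and have a compact Clifford-Klein form. Then:
\begin{enumerate}
\item $\rk\h<\rk\g$ \cite{k1} and $\ark\h<\ark\g$ \cite{ben}, \cite[Theorem 8]{bt1};
\item the center of $H$ is compact \cite[Corollary 3]{bl};
\item no reductive $L\subset G$ has $\fa_l\subset W\cdot\fa_h$ and $d(L)>d(H)$ \cite[Theorem 1.5]{k2}.
\end{enumerate}
\end{theorem}

\begin{definition}
{\rm A connected semisimple subgroup $H\neq 1,G$ without compact factors is \emph{admissible} if $G/H$ has a compact Clifford-Klein form.}
\end{definition}

Replacing $H$ by a co-compact subgroup does not affect the problem. By Theorem \ref{old}(2), it suffices to show that exceptional groups have no admissible subgroups.

The cohomology of the compact dual of $G/K$ is $E(\g)\otimes\Lambda P(\g)$, where $E(\g)$ is the algebra of characteristic classes \cite{ghv}. The space $P(\g)$ has a basis of degrees $2e-1$, where $e$ runs through the degrees of the basic invariants on which the Cartan involution acts by $-1$. We call these $e$ the \emph{outer degrees}. Inner algebras have none. For a complex algebra they are the degrees of its Weyl group. They are $3,5,\dots$ for $\fsl(n,\R)$ ($n\geq3$) and $\su^*(2n)$; they are $5,9$ for $\e_{6(6)}$ and $\e_{6(-26)}$; and $(p+q)/2$ is the only one for $\so(p,q)$ with $pq$ odd.

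\begin{theorem}[{\cite[Sections 2--4]{th}}, see also \cite{mor}]\label{coh}
If $H$ is admissible, then the restriction $P(\g)\to P(\h)$ is onto, and the image of $E(\g)\to E(\h)$ contains the top degree part of $E(\h)$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.3]{kmt}}]\label{sphere}
If $H$ is connected and reductive and $G/H$ has a compact Clifford-Klein form, then the sphere bundle of $K\times_{K\cap H}(\p/\p_h)$ is fibre homotopy trivial.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.10, Proposition 1.13]{kt}}]\label{anosov}
Let $\rk\h=\rk\g-1$ and let $\Gamma\backslash G/H$ be a compact form. Then $\Gamma$ is word hyperbolic, $\dim\partial\Gamma=d(G)-d(H)-1$, and $\Gamma$ is Anosov with respect to some simple restricted root $\alpha$. If $W\cdot\fa_h$ meets the positive chamber exactly in the wall of a simple root, then $\alpha$ can be taken to be that root.
\end{theorem}

We use Dynkin's classification of subalgebras and their indices \cite{dyn}. In particular, a proper semisimple subalgebra of $F_4$, $E_6$, $E_7$ or $E_8$ lies in one of the following:
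\begin{itemize}
\item[$F_4$:] $B_4$, $C_3+A_1$, $2A_2$, $G_2+A_1$, $A_1$;
\item[$E_6$:] $F_4$, $D_5$, $C_4$, $A_5+A_1$, $3A_2$, $G_2+A_2$, $G_2$, $A_2$;
\item[$E_7$:] $E_6$, $D_6+A_1$, $A_7$, $F_4+A_1$, $A_5+A_2$, $G_2+C_3$, $G_2+A_1$, $A_2$, $2A_1$, $A_1$;
\item[$E_8$:] $E_7+A_1$, $D_8$, $E_6+A_2$, $A_8$, $G_2+F_4$, $2A_4$, $A_2+A_1$, $B_2$, $A_1$.
\end{itemize}
So it has at most $16$, $24$, $36$ or $64$ positive roots, respectively.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|c|c|}\hline
$\g$&$\fk$&$\Sigma$&$d(G)$&$\nu(G)$&$m(G)$\\\hline\hline
$\g_{2(2)}$&$\so(4)$&$G_2$&8&3&\\\hline
$\f_{4(4)}$&$\fsp(3)+\su(2)$&$F_4$, $s=1$&28&7&8\\\hline
$\e_{6(6)}$&$\fsp(4)$&$E_6$&42&7&\\\hline
$\e_{6(2)}$&$\su(6)+\su(2)$&$F_4$, $s=2$&40&10&13\\\hline
$\e_{6(-14)}$&$\so(10)+\so(2)$&$BC_2$&32&15&\\\hline
$\e_{7(7)}$&$\su(8)$&$E_7$&70&10&17\\\hline
$\e_{7(-5)}$&$\so(12)+\su(2)$&$F_4$, $s=4$&64&16&23\\\hline
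$\e_{7(-25)}$&$\e_6+\so(2)$&$C_3$, $s=8$&54&10&25\\\hline
$\e_{8(8)}$&$\so(16)$&$E_8$&128&17&29\\\hline
$\e_{8(-24)}$&$\e_7+\su(2)$&$F_4$, $s=8$&112&28&43\\\hline
\end{tabular}
\caption{Long roots have multiplicity $1$ and short roots have multiplicity $s$. In $BC_2$ the roots $e_1\pm e_2$, $e_i$, $2e_i$ have multiplicities $6,8,1$. The numbers $\nu$ and $m$ are explained in Section \ref{sec:flags}.}\label{t1}
\end{table}

\section{Opposite flags and sieving conditions}\label{sec:flags}
\subsection{The obstruction}
For $X\in\fa$ let $\q_X$ be the parabolic subalgebra given by the roots with $\alpha(X)\geq0$. Let $P_X=L_XN_X$ be the corresponding subgroup and $\mathcal F_X=G/P_X$ the set of conjugates of $\q_X$. The Bruhat cells of $\mathcal F_X$ are the orbits $N\q_Y$, $Y\in WX$. The orbit $O_X=H\q_X$ is compact when $X\in\fa_h$, and $\dim O_X\leq n(H)$.

Suppose that $-X\in WX$. Two points of $\mathcal F_X$ are \emph{opposite} if the pair is conjugate to $(\q_X,\q_{-X})$. Equivalently, the Killing form pairs their nilradicals non-degenerately. To $\eta\in\mathcal F_X$ attach the top exterior power $\ell(\eta)$ of its nilradical, a line in $V_X=\Lambda^{\dim N_X}\g$. Then $\eta,\eta'$ are opposite if and only if $\ell(\eta)$, $\ell(\eta')$ are not orthogonal. We call a subset of $\mathcal F_X$ \emph{isotropic} if it contains no opposite pair.

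We shall assume that
\begin{equation}\label{S}
-X\in WX\quad\text{for all }X\in\fa_h.
\end{equation}
This holds if $-1$ belongs to the little Weyl group of $\g$ or of $\h$.

\begin{theorem}\label{flags}
Let $G$ be semisimple and let $H$ be admissible and satisfy \eqref{S}. Then there are $0\neq X\in\fa_h$ and $Y\in WX$ such that the closure of the cell $N\q_Y$ is isotropic and the set $\{g\in G\mid gO_X\cap N\q_Y\neq\emptyset\}$ has non-empty interior.
\end{theorem}

\begin{proof}
Let $\Gamma\backslash G/H$ be a compact form, and write $G=\Gamma CH$ with $C$ compact. The non-compact group $H$ acts properly on $\Gamma\backslash G$, so there are $x_n\in G$ with $\Gamma x_n\to\infty$. All limits below are taken along a fixed non-principal ultrafilter. The signs of the roots divide $\fa_h\setminus\{0\}$ into finitely many convex cones. Choose one point $X^1,\dots,X^t$ in each.

\emph{Step 1.} Let $g\in G$. By the Cartan decomposition of $H$ there are $k_n\in K\cap H$ and $X_n\in\fa_h$ such that
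\begin{equation}\label{ret}
x_ng\,k_n\exp X_n\in\Gamma C'
\end{equation}
for a compact set $C'$. Necessarily $X_n\to\infty$. Project $X_n$ to the subspace of $\fa_h$ annihilated by all roots which are bounded on the sequence. This changes $X_n$ by a bounded amount, so \eqref{ret} persists with a larger $C'$. Now every root either vanishes on $X_n$ or tends to $\pm\infty$, and $X_n$ lies in the cone of some $X^i$. Put $i(g)=i$, $k=\lim k_n$ and $\eta(g)=gk\,\q_{X^i}\in gO_{X^i}$.

\emph{Step 2.} We claim that $\eta(g)$, $\eta(g')$ are not opposite if $i(g)=i(g')=i$. Write $X=X^i$, and let $k_n',X_n'$ be the data of $g'$. Put $b_n=k_n^{-1}g^{-1}g'k_n'$. By \eqref{ret} there are $\gamma_n\in\Gamma$ which differ from
$$y_n=\exp(-X_n)\,b_n\exp X_n'$$
by bounded factors on the left and on the right.

Choose $w\in N_K(\fa)$ with $wX=-X$. By \eqref{S} the vectors $wX_n$ and $-X_n$ are $W$-conjugate. Every root has the same sign on both, so they are equal. If the two flags were opposite, $\lim w^{-1}b_n$ would lie in the open set $N_{-X}L_XN_X$. Then $w^{-1}b_n=u_nl_nv_n$ with convergent factors, and
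$$y_n=w\,(e^{X_n}u_ne^{-X_n})\,l_n\,e^{X_n+X_n'}\,(e^{-X_n'}v_ne^{X_n'}).$$
Both bracketed terms tend to $1$, while $X_n+X_n'\in\fa_h$ tends to infinity. So infinitely many elements of $\Gamma$ lie in $C''HC''$ for a compact $C''$. This contradicts properness.

\emph{Step 3.} Let $U_i\subset V_{X^i}$ be the span of the lines $\ell(\eta(g))$ with $i(g)=i$. The tuple $(U_1,\dots,U_t)$ has two properties:
\begin{itemize}
\item each $U_i$ is totally isotropic;
\item for every $g\in G$ there are $i$ and $\eta\in gO_{X^i}$ with $\ell(\eta)\subset U_i$.
\end{itemize}
The tuples of the same dimensions with these properties form a closed $G$-invariant subset of a product of Grassmannians. A connected triangular group, such as $AN$, fixes a point in every non-empty closed invariant subset of a real projective space \cite{vin}. So we may assume that all $U_i$ are $AN$-invariant.

The sets $Z_i=\{\eta\mid\ell(\eta)\subset U_i\}$ are then closed isotropic unions of Bruhat cells. For every $g$, some $gO_{X^i}$ meets one of the finitely many cells of $Z_i$. Baire's theorem completes the proof.
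\end{proof}

\subsection{A lower bound for $n(H)$}
A \emph{frame} is a basis of $\fa^*$ consisting of mutually orthogonal positive roots.

\begin{proposition}\label{size}
Let $H$ be admissible and satisfy \eqref{S}. Then $n(H)\geq\nu(G)$, where $\nu(G)$ is given in Table \ref{t1}. For a complex exceptional group, $\nu(G)$ is twice the value for the split real form.
\end{proposition}

\begin{proof}
Take $X,Y$ from Theorem \ref{flags} and put $I=\{\alpha\in\Sigma^+\mid\alpha(Y)>0\}$. The cell $N\q_Y$ has codimension $\sum_{\alpha\in I}\dim\g_\alpha$. The manifold $\{(g,\eta)\in G\times O_X\mid g\eta\in N\q_Y\}$ projects onto a set with non-empty interior in $G$. Hence
$$\sum_{\alpha\in I}\dim\g_\alpha\leq\dim O_X\leq n(H).$$
If $\beta\in\Sigma^+$ and $\beta(Y')\leq0$, then $\q_{s_\beta Y'}$ lies in the closure of $N\q_{Y'}$. If $I$ missed a frame, the reflections in its roots would therefore bring $\q_{-Y}$ into the closure of $N\q_Y$, which is isotropic. Thus \emph{$I$ meets every frame}. We now estimate the size of $I$.

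\emph{Types $G_2$, $BC_2$, $C_3$.} The positive roots of $G_2$ split into three frames, which gives $3$. In $BC_2$ the frames $\{e_1\pm e_2\}$ and $\{e_1,e_2\}$ give $6+8+1$. In $C_3$ the set $I$ contains a long root. If it contains two, it contains their half-sum, which gives $10$. Otherwise the frames $\{2e_i,e_j\pm e_k\}$ force two short roots.

\emph{Type $F_4$.} The long positive roots split into three frames, and so do the short ones. Suppose that $I$ has exactly one root in each of these six frames. The union of a long and a short frame is conjugate to the union of the frames $\{e_1\pm e_2,e_3,e_4\}$ and $\{e_3\pm e_4,e_1,e_2\}$, and $I$ meets both. It follows that no long root of $I$ is orthogonal to a short root of $I$. Up to $W$ and signs, $I$ then contains $e_1$, $e_1+e_2$, $e_1+e_3$, $e_1+e_4$. Apart from $\pm e_1$, only the short roots $\pm\frac12(1,1,1,1)$ are orthogonal to none of the last three. So $I$ cannot have three short roots, a contradiction. Thus $|I|\geq7$ with at least three short roots, which gives $4+3s$.

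\emph{Type $E_7$.} There are $63$ positive roots, so averaging over frames gives $|I|\geq9$. Equality means that $I$ meets each frame exactly once. Since any two orthogonal positive roots lie in a frame, no two roots of $I$ would be orthogonal. The Gram matrix of eight of them would be invertible modulo $2$, which is impossible in rank $7$. So $|I|\geq10$.

\emph{Type $E_8$.} The roots orthogonal to a given root form a system $E_7$. Each positive root outside $I$ is therefore orthogonal to at least $10$ roots of $I$. This gives $63|I|\geq10(120-|I|)$, so $|I|\geq17$.

\emph{Type $E_6$.} By \eqref{S}, $Y$ lies in a $W$-translate $\fa'$ of the fixed space of $-w_0$. The roots restrict to a system $F_4$ on $\fa'$. Over each restricted root lie one root or two orthogonal roots, and the product of their reflections induces the corresponding reflection of $\fa'$. The argument above shows that the restrictions of $\pm I$ meet every frame of $F_4$. So $|I|\geq7$.

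For complex groups all multiplicities are doubled.
\end{proof}

\subsection{Centralizers}
\begin{proposition}\label{centr}
Let $\g$ be absolutely simple and let $H$ be admissible and satisfy \eqref{S}.
\begin{enumerate}
\item $\h^c$ is not contained in $C_3+A_1\subset F_4$, $C_4\subset E_6$, $A_7\subset E_7$ or $D_8\subset E_8$.
\item If $\g^c=E_7$ (resp.\ $E_8$), then $\h^c$ is not contained in the centralizer of a semisimple element of $G^c$ whose centralizer has at most $26$ (resp.\ $44$) positive roots.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $S$ be the Zariski closure of the cell of Theorem \ref{flags} in the complex flag variety. It is isotropic, and it is invariant under a Borel subgroup $B$ of $G^c$. The orbit $O^c=H^c\q_X^c$ is projective. So the set of $g\in G^c$ with $gO^c\cap S\neq\emptyset$ is Zariski closed. It contains an open subset of $G$, hence equals $G^c$.

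Let $T\subset B$ be a maximal torus and $\varpi$ a Chevalley involution inverting $T$. We claim that no automorphism $\sigma$ fixing $\h$ pointwise has a conjugate $g\sigma g^{-1}=b\varpi b'$ with $b,b'\in B$. Such a conjugate fixes $gO^c$ pointwise, hence fixes a point of $S$. Then $S\cap b\varpi b'S=b(S\cap\varpi S)$ is non-empty. By Borel's theorem $S\cap\varpi S$ contains a $T$-fixed point $\eta$. The points $\eta$ and $\varpi\eta$ of $S$ are opposite, which proves the claim.

The subalgebras in (1) are the fixed algebras of Chevalley involutions, so (1) follows.

For (2), let $t\in T$ be such an element and $r=7$ or $8$ the rank. On average a frame of the complex root system contains fewer than three roots trivial on $t$, since $7\cdot26<3\cdot63$ and $8\cdot44<3\cdot120$. Choose a frame $\beta_1,\dots,\beta_r$ with $\beta_j(t)\neq1$ for $j\geq3$.

Each fundamental weight $\omega$ is orthogonal to a pair of orthogonal roots, and all such pairs are conjugate. So the module with highest weight $\omega$ has an extreme weight $\lambda$ in the span of $\beta_3,\dots,\beta_r$. The groups $SL_2$ of these roots commute, and $t$ centralizes none of them. Conjugating $t$ by a generic element of their product gives an element which sends a vector of weight $\lambda$ to a vector with non-zero component of weight $-\lambda$.

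Thus the function $g\mapsto\langle gtg^{-1}v_\omega,v_\omega\rangle$ is not identically zero, where $v_\omega$ is a highest vector and $\langle\ ,\ \rangle$ is the invariant bilinear form. Choose $g$ at which these functions are non-zero for all $\omega$. Then $gtg^{-1}$ lies in the open Bruhat cell, which corresponds to $B\varpi B$. The claim now gives (2).
\end{proof}

\subsection{Corank one}
For a simple restricted root $\alpha$ let $m(\alpha)$ be the sum of $\dim\g_\beta$ over all $\beta\in\Sigma^+$ with $\langle\beta,\alpha\rangle>0$. Put $m(G)=\max_\alpha m(\alpha)$. The values in Table \ref{t1} are computed by noting that $s_\alpha$ permutes $\Sigma^+\setminus\{\alpha\}$. For example, in type $F_4$ one gets $5+3s$ for long $\alpha$ and $3+5s$ for short $\alpha$.

\begin{proposition}\label{corank}
Let $\g$ be one of the seven algebras for which $m(G)$ is listed. If $H$ is admissible, then $\rk\h\leq\rk\g-2$, except possibly for $(\g,\h)=(\e_{7(-25)},\e_{6(-14)})$.
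\end{proposition}

\begin{proof}
Suppose that $\rk\h=\rk\g-1$, and take $\alpha$ from Theorem \ref{anosov}. Let $X$ be the fundamental coweight of $\alpha$. The Anosov boundary map embeds $\partial\Gamma$ in $\mathcal F_X$ as a set of pairwise opposite points.

The group $U=N_{-X}\cap P_{\alpha^\vee}$ has codimension $m(\alpha)$ in $N_{-X}$. It fixes the point $\alpha^\vee$ of the visual boundary of $G/K$. So all points of $U\q_X$ make the same acute Tits angle with $\alpha^\vee$, and $U\q_X$ is isotropic. Hence the part of $\partial\Gamma$ in the open cell $N_{-X}\q_X$ injects continuously into $N_{-X}/U$. The same holds in all translates of this cell, so $\dim\partial\Gamma\leq m(\alpha)$. This gives
$$n(H)\geq d(G)-m(G)-\rk\g .$$
In the order of Table \ref{t1}, the right side equals $16$, $23$, $46$, $37$, $26$, $91$, $65$. The first two bounds force $\h=\so(4,5)$ and $\h=\f_{4(4)}$, which have real rank $4$, contrary to the assumption. The bound $26$, with $\rk\h=2$, forces $\h=\e_{6(-14)}$. The other bounds exceed the number of positive roots of any proper semisimple subalgebra.
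\end{proof}

\section{Sphere bundles and the second step of the proof}
\begin{lemma}\label{wu}
Let $H$ be admissible. Let $K'\to K$ be a homomorphism of compact connected groups, and $K_0\subset K'$ a closed connected subgroup whose image normalizes $H$. Let $\pm\beta_i$ be the non-zero weights of $K_0$ on $\p_h$.
\begin{enumerate}
\item The sphere bundle of $K'\times_{K_0}\p_h$ is stably fibre homotopy trivial.
\item $\sum\beta_i^{\ell-1}=0$ in $H^*(K'/K_0;\mathbb F_\ell)$ for every odd prime $\ell$.
\item Let $K'$ be simply connected and $K_0$ a torus. Then $\varphi=\sum\beta_i^2$ is congruent modulo $3$, on the cocharacter lattice of $K_0$, to a combination of the basic invariant forms of the simple factors of $K'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The product of $H$ with the image of $K_0$ contains $H$ co-compactly, so Theorem \ref{sphere} applies to it. The bundle associated with $\p$ is trivial, which gives (1). The class in (2) is the first Wu class, a stable fibre homotopy invariant \cite[\S19]{ms}. In (3) the group $K'$ is $2$-connected. By the Serre spectral sequence, the kernel of $H^4(BK_0;\mathbb F_3)\to H^4(K'/K_0;\mathbb F_3)$ is the transgression of $H^3(K';\mathbb F_3)$, which is spanned by the basic forms.
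\end{proof}

\begin{proposition}\label{three}
Let $\g$ be $\e_{6(6)}$, $\e_{7(7)}$ or $\e_{8(8)}$, and let $H$ be admissible and inner. There is $c\in\mathbb F_3$ such that every simple ideal of $\h$, of Dynkin index $j$ in $\g^c$, is one of the following (congruences are modulo $3$):
\begin{itemize}
\item $\fsl(2,\R)$, and then $cj\equiv2$;
\item $\so(p,q)$ with $p\leq q$, $p+q\geq5$, where $p=1$ or $p\equiv q$, and then $cj\equiv p$;
\item $\su(1,q)$ with $q\equiv2$, or $\fsp(p,q)$ with $p\equiv q$;
\item $\f_{4(-20)}$, $\e_{6(-14)}$, $\e_{7(7)}$ or $\e_{7(-25)}$.
\end{itemize}
\end{proposition}

\begin{proof}
Here $\fk$ is simple of index one and $\pi_1(K)=\mathbb Z/2$. Apply Lemma \ref{wu}(3) to the universal cover of $K$ and a torus covering a maximal torus of $K\cap H$. Twice any coroot of $\h^c$ is a cocharacter of this torus. So $\varphi(Z)\equiv cj\,(Z,Z)$ on the coroot lattice of each ideal, where $(\alpha^\vee,\alpha^\vee)=2$ for long roots $\alpha$ of the ideal.

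For $\so(p,q)$ we have $\varphi=q\sum x_i^2+p\sum y_i^2$, which gives the second item. For $\fsp(2n,\R)$, $n\geq2$, we have $\varphi=(n+2)\sum x_i^2+(\sum x_i)^2$, which is excluded.

For the other ideals let $h^\vee$ be the dual Coxeter number and $\alpha$ a long root. If $\alpha$ is non-compact, there are $h^\vee-2$ pairs of roots with sum $\alpha$, and each contains one non-compact root. So $\varphi(\alpha^\vee)=h^\vee+2$. If $\alpha$ belongs to a simple ideal of $\fk_h$ with dual Coxeter number $h_1^\vee$, then $\varphi(\alpha^\vee)=2(h^\vee-h_1^\vee)$. All these values must be congruent to $2cj$. They include:
\begin{itemize}
\item $4$ for $\fsl(2,\R)$;
\item $p+q+2$, $2p$ (if $q\geq2$) and $2q$ (if $p\geq2$) for $\su(p,q)$;
\item $2p$ and $2q$ for $\fsp(p,q)$, and $2n$ and $2n-4$ for $\so^*(2n)$;
\item the pairs $(6,4)$, $(10,14)$, $(12,20)$, $(16,32)$ for $\g_{2(2)}$, $\f_{4(4)}$, $\e_{6(2)}$, $\e_{7(-5)}$.
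\end{itemize}
The assertion follows.
\end{proof}

\begin{lemma}\label{nine}
Let $H$ be admissible. If $\g$ is in Table \ref{t1}, then $\h$ has no ideal $\f_{4(-20)}$. If $\g$ is the complex algebra $E_6$, then $\h\neq\e_{6(-26)}$.
\end{lemma}

\begin{proof}
Otherwise $\fk_h$ contains $\so(9)$, acting on $\p_h$ by one $16$-dimensional spin module plus trivial and vector modules. This $\so(9)$ has index one in a simple ideal of $\fk$, because $F_4$ has index one in every exceptional algebra containing it. That ideal is $\so(10)$, $\so(12)$, $\so(16)$, $\e_6$ or $\e_7$, so $\so(9)$ lies in a subalgebra $\so(10)\subset\fk$.

Apply Lemma \ref{wu}(1) to $S^9=Spin(10)/Spin(9)$. The vector module gives a stably trivial bundle. The spin module gives the generator of $\widetilde{KO}(S^9)=\mathbb Z/2$ \cite{abs}, whose image under the $J$-homomorphism is non-zero \cite{ad}. This is a contradiction.
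\end{proof}

\begin{lemma}\label{sym}
The subalgebras $\so^*(10)\subset\e_{6(2)}$, $\e_{6(-14)}\subset\e_{7(-5)}$ and $\e_{6(-14)}\subset\e_{7(-25)}$ are not admissible.
\end{lemma}

\begin{proof}
In each case $(\g,\h+\so(2))$ is a symmetric pair \cite{ber}, and a maximal torus of $K$ normalizes $H$. We apply Lemma \ref{wu}.

For $\e_{6(2)}$ take $K'=SU(6)\times SU(2)$ and $K'/K_0=\C P^5\times\C P^1$. The weights are $z_{ij}+y$, where $z_{ij}=x_i+x_j+x_6$ and $i<j\leq5$. The classes $x=x_6$ and $y$ generate the cohomology, and $y^2=0$. The power sums of $x_1,\dots,x_6$ vanish, so
$$\sum e^{z_{ij}}=15e^x-6e^{2x}+e^{3x}.$$
Hence $\sum z_{ij}^3=-6x^3$ and $\sum z_{ij}^4=0$. Thus $\sum(z_{ij}+y)^4=-24x^3y$, which is non-zero modulo $5$.

For $\e_{7(-5)}$ take $K'=Spin(12)\times SU(2)$. The $16$ weights are $\frac12(\pm x_1\pm\dots\pm x_5+x_6)+y$, with a fixed parity of signs. So $\varphi=4\sum x_i^2+16x_6y+16y^2$, and the mixed term contradicts Lemma \ref{wu}(3).

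For $\e_{7(-25)}$ take $K'=E_6$. The weights form the summand $16$ of the module $27=1+16+10$ restricted to $D_5$. A coroot of $D_5$ has $\varphi=8$. The reflection in a root outside $D_5$ exchanges six pairs of weights of the $27$, and each pair has one member in the $16$. Its coroot therefore has $\varphi=6$. The two coroots have equal length and $8\not\equiv6\pmod3$, which again contradicts Lemma \ref{wu}(3).
\end{proof}

\section{Proof of Theorem \ref{hyp}}\label{sec:hyp}
Let $n=q+1\geq3$, which is odd. On $\R^{2n+1}$ take the form $Q=x_0^2+2\sum_{i=1}^nx_ix_{-i}$ and the standard Euclidean norm. The quadrics $Y_\pm=\{Q=\pm1\}$ carry invariant volumes, and $Y_-$ is a double cover of $\mathbf H^{q+2,q}$. Suppose that $\Gamma\subset SO_0(n+1,n)$ acts properly and co-compactly on $Y_-$.

Write $\gamma=kak'$, where $k,k'\in K$ and $a$ multiplies $x_{\pm i}$ by $e^{\pm\lambda_i}$, with $\lambda_1\geq\dots\geq\lambda_n\geq0$. Put $s(\gamma)=\sum\lambda_i$ and $U(\gamma)=k\operatorname{span}(e_1,\dots,e_n)$. Let $|\gamma|$ denote word length, and let $c,C$ denote positive constants which may change.

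By Theorem \ref{anosov}, $\Gamma$ is hyperbolic and Anosov for the root $\lambda_n$. This has the following consequences \cite{ggkw}. First, $\lambda_n(\gamma)\geq c|\gamma|-C$. Second, there are pairwise transverse maximal isotropic subspaces $V_\xi$, $\xi\in\partial\Gamma$, such that $U(\gamma)\to V_\xi$ as $\gamma\to\xi$.

\begin{lemma}\label{lin}
For $x\in Y_+$ and $T\geq1$, the set $S_x=\{\gamma\mid\|\gamma^{-1}x\|\leq2\}$ has at most $CT$ elements of length at most $T$. The constant $C$ does not depend on $x$.
\end{lemma}

\begin{proof}
We claim that there is $R$, independent of $x$, such that for any three points of $S_x$ one of the three Gromov products is at most $R$. Suppose not. Since $S_{\gamma x}=\gamma S_x$, we can move the centers of the offending triangles to the identity. We obtain $x_k\in Y_+$ and triples in $S_{x_k}$ converging to distinct points $\xi_1,\xi_2,\xi_3\in\partial\Gamma$.

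For $\gamma\in S_x$ and a unit vector $v\in U(\gamma)$,
$$|Q(x,v)|=|Q(\gamma^{-1}x,\gamma^{-1}v)|\leq2e^{-\lambda_n(\gamma)} .$$
Since $\|x_k\|\geq1$, a limit point $z$ of $x_k/\|x_k\|$ is orthogonal to all three $V_{\xi_i}$. Also $Q(z)\geq0$. If $Q(z)=0$, then $z$ lies in all $V_{\xi_i}$, contrary to transversality. If $Q(z)>0$, then $z^\perp\cong\R^{n,n}$ contains three pairwise transverse isotropic $n$-planes. Relative to the first two, the third is the graph of an invertible skew-symmetric $n\times n$ matrix. This is impossible for odd $n$, and the claim follows.

Among the elements of $S_x$ of length at most $T$, choose two at maximal distance. By the claim, all the others lie within a bounded distance of a geodesic joining these two. That geodesic has length at most $2T$.
\end{proof}

Let $D_+=\{x\in Y_+\mid\|x\|\leq2\}$. For a small fixed $\varepsilon$, the set $D_+\cap aD_+$ contains all points of $Y_+$ with $|x_i|\leq\varepsilon$ and $|x_{-i}|\leq\varepsilon e^{-\lambda_i}$ for $1\leq i\leq n$. Hence $\operatorname{vol}(D_+\cap\gamma D_+)\geq ce^{-s(\gamma)}$. Integrating the bound of Lemma \ref{lin} over $D_+$ gives
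\begin{equation}\label{pack}
\sum_{|\gamma|\leq T}e^{-s(\gamma)}\leq CT .
\end{equation}

Now choose a compact $K$-invariant set $D_-\subset Y_-$ with $\Gamma D_-=Y_-$. For large $R$, the set $B_R=\{x\in Y_-\mid\|x\|\leq R\}$ has volume at least $cR^{2n-1}$. On $D_-$ we have $\max_{i>0}|x_i|\geq c$. So $\gamma D_-$ meets $B_R$ only if $e^{\lambda_n}\leq CR$, and then $|\gamma|\leq C\log R$. The map $x\mapsto(x_1,\dots,x_{n-1})$ is a submersion on $Y_-$. For such $\gamma$ we therefore have
$$\operatorname{vol}(\gamma D_-\cap B_R)=\operatorname{vol}\{x\in D_-\mid\|ax\|\leq R\}\leq C\prod_{i<n}Re^{-\lambda_i}\leq CR^ne^{-s(\gamma)} .$$
Summing over $\gamma$ and using \eqref{pack} gives $R^{2n-1}\leq CR^n\log R$. This is false for large $R$. \qed

\section{Proof of Theorem \ref{main}}
Suppose that $H$ is admissible. We consider the groups case by case.

\medskip\noindent\textbf{1. Complex groups.}
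Here $E(\g)=\R$, so $E(\h)=\R$ by Theorem \ref{coh}. The simple ideals of $\h$ are therefore complex, or among $\fsl(2k+1,\R)$, $\su^*(2k)$, $\so(1,2k-1)$, $\e_{6(-26)}$ \cite{ghv}. Their outer degrees, counted with multiplicity, occur among the degrees of $\g$:
\begin{gather*}
G_2:\ 2,6;\qquad F_4:\ 2,6,8,12;\qquad E_6:\ 2,5,6,8,9,12;\\
E_7:\ 2,6,8,10,12,14,18;\qquad E_8:\ 2,8,12,14,18,20,24,30.
\end{gather*}
So there is at most one complex ideal, and it has type $A_1$, $G_2$ or $F_4$. The other possible ideals are $\so(1,9)$ and $\e_{6(-26)}$ in $E_6$, $\so(1,11)$ in $E_7$, and $\so(1,15)$ in $E_8$. The algebra $\e_{6(-26)}$ is excluded by Lemma \ref{nine}.

Suppose that there is no ideal $F_4$. Then \eqref{S} holds. Comparing degrees and ranks gives $n(H)\leq2,12,12,12,16$ in the five cases. These numbers are less than $\nu(G)=6,14,14,20,34$, contrary to Proposition \ref{size}.

It remains to consider $\h=F_4$ in $E_6$ or $E_7$. In $E_6$ both a-hyperbolic ranks equal $4$, contrary to Theorem \ref{old}(1). In $E_7$ take $L=E_{7(-5)}$. Both $\fa_l$ and $\fa_h$ are spanned by subsystems $D_4$, and all these are conjugate. Since $d(L)=64>52=d(H)$, Theorem \ref{old}(3) excludes this case.

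\medskip\noindent\textbf{2. The algebras $\f_{4(-20)}$ and $\e_{6(-26)}$.}
They have a-hyperbolic rank one, while $\ark\h\geq1$. Theorem \ref{old}(1) excludes them. From now on $\g$ is in Table \ref{t1}, and $\h$ has no ideal $\f_{4(-20)}$ by Lemma \ref{nine}.

\medskip\noindent\textbf{3. The algebra $\e_{6(6)}$.}
Its outer degrees are $5,9$, and $E(\g)=\R[u]/(u^3)$ with $\deg u=8$. By Theorem \ref{coh}, an ideal of $\h$ which is not inner is $\so(1,9)$, $\so(3,7)$ or $\so(5,5)$. The first two are impossible since $\so(7)\not\subset\fsp(4)$. The third has a-hyperbolic rank $4$, as does $\g$.

So $\h$ is inner, of complex rank at most $4$ and real rank at most $3$. By Theorem \ref{coh}, $d(H)$ is $8$ or $16$. If $d(H)=8$, then $n(H)\geq7$ forces $\h=\so(1,8)$, $\su(1,4)$ or $\fsp(1,2)$. The first contains $\so(7)$, and the other two contradict Proposition \ref{three}. If $d(H)=16$, then $n(H)\geq13$, so $\h^c$ is $B_4$, $C_4$ or $F_4$. No real form of $B_4$ has $d=16$, and for $F_4$ only $\f_{4(-20)}$ does. Proposition \ref{centr}(1) excludes $C_4$.

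\medskip
In the remaining cases $\g$ is inner. Thus \eqref{S} holds, and $\h$ is inner by Theorem \ref{coh}.

\medskip\noindent\textbf{4. The algebras $\g_{2(2)}$ and $\e_{6(-14)}$.}
Here $\h$ has real rank one. In $\e_{6(-14)}$ the bound $n(H)\geq15$ leaves only $\f_{4(-20)}$, which has been excluded. In $\g_{2(2)}$ the bound $n(H)\geq3$ leaves only $\su(1,2)$. The space $G_{2(2)}/SU(1,2)$ is the double cover of $\mathbf H^{4,2}$, so Theorem \ref{hyp} (or \cite{li}) applies.

\medskip\noindent\textbf{5. The algebras with $\Sigma$ of type $F_4$ or $C_3$.}
By Proposition \ref{corank}, $\rk\h\leq2$. In $\e_{7(-25)}$ it equals $2$ only for $\e_{6(-14)}$. Table \ref{t2} lists the inner algebras $\h$ which satisfy these conditions and $n(H)\geq\nu(G)$, and whose complexification embeds in $\g^c$. We do not claim that the real embeddings exist.

\begin{table}[ht]
\centering
\begin{tabular}{|c|l|c|}\hline
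$\g$&$\h$&excluded by\\\hline\hline
$\f_{4(4)}$&$\fsp(1,2)$, $\fsp(1,2)+\fsl(2,\R)$&Proposition \ref{centr}(1)\\
&$\so(1,8)$, $\so(2,6)$, $\so(2,7)$&$\su(4)\not\subset\fk$\\
&$\so(2,5)$&(a)\\\hline
$\e_{6(2)}$&$\fsp(1,3)$, $\fsp(2,2)$&Proposition \ref{centr}(1)\\
&$\su(2,3)$, $\su(2,4)$, $\su(1,5)+\fsl(2,\R)$&(b)\\
&$\so(2,6)$, $\so(2,7)$, $\so(2,8)$&(b)\\
&$\so^*(10)$&Lemma \ref{sym}\\\hline
$\e_{7(-5)}$&$\su(2,5)$, $\su(2,6)$&Proposition \ref{centr}(1)\\
&$\so(2,9)$, $\so(2,10)$, $\so^*(10)$&(b)\\
&$\e_{6(-14)}$&Lemma \ref{sym}\\\hline
$\e_{7(-25)}$&$\su(1,6)$, $\su(1,7)$, $\fsp(1,3)$&Proposition \ref{centr}(1)\\
&$\e_{6(-14)}$&Lemma \ref{sym}\\\hline
$\e_{8(-24)}$&$\e_{6(-14)}$&Proposition \ref{centr}(2)\\\hline
\end{tabular}
\caption{The candidates in case 5.}\label{t2}
\end{table}

(a) The Weyl group of $\fsp(3)+\su(2)$ contains $-1$, so $E(\g)$ lives in degrees divisible by $4$. Since $d(H)=10$, Theorem \ref{coh} excludes $\so(2,5)$.

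(b) Take $L=SO^*(10)$ in $E_{6(2)}$ and $L=E_{6(-14)}$ in $E_{7(-5)}$, so that $d(L)=20$ or $32$. In each entry $d(H)<d(L)$. All ideals involved have index one, so $\fa_h$ and $\fa_l$ are each spanned by two orthogonal coroots of $\g^c$. All such pairs are conjugate under $G^c$. Hyperbolic elements of $\g$ which are conjugate under $G^c$ are conjugate under $G$ \cite{ok}. Thus $\fa_l\subset W\cdot\fa_h$, and Theorem \ref{old}(3) applies.

\medskip\noindent\textbf{6. The algebra $\e_{8(8)}$.}
The algebra $\h^c$ has at least $17$ positive roots. By Proposition \ref{centr} it lies in none of $D_8$, $A_8$, $E_6+A_2$, $2A_4$, $A_7+A_1$; the last four are centralizers with at most $39$ positive roots. So it lies in $E_7+A_1$ or $G_2+F_4$.

In the first case its projection to $E_7$ has at least $16$ positive roots. If this projection is proper, it lies in $A_7$, $D_6+A_1$, $A_5+A_2$, $E_6$ or $F_4+A_1$. Then $\h^c$ lies in $A_7+A_1$, $D_8$, $E_6+A_2$ or $G_2+F_4$. If $\h^c\subset G_2+F_4$, its projection to $F_4$ has at least $11$ positive roots. It does not lie in $B_4$, because $G_2+B_4\subset D_8$, so it is all of $F_4$.

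Hence $\h$ has an ideal of type $F_4$ or $E_7$. Proposition \ref{three} and Lemma \ref{nine} leave $\e_{7(7)}$ and $\e_{7(-25)}$. The first contradicts Proposition \ref{corank}. The second is impossible since $\e_6\not\subset\so(16)$.

\medskip\noindent\textbf{7. The algebra $\e_{7(7)}$.}
We have $n(H)\geq10$, $\rk\h\leq5$ and $\fk_h\subset\su(8)$. By Proposition \ref{three}, every simple ideal of $\h$ is one of
\begin{gather*}
\fsl(2,\R),\ \su(1,2),\ \so(1,4),\\
\su(1,5),\ \so(1,8),\ \fsp(2,2),\ \so(1,6),\ \so(2,5),\ \so(4,4),\ \so(3,6).
\end{gather*}
Those in the first line have $n=1,3,3$ and complex ranks $1,2,2$. If only these occur, then $\h^c$ has rank $7$ and is thus $3A_2+A_1$. But $E_7$ has no such subalgebra. So $\h=\h_1+\h'$ with $\h_1$ in the second line.

The algebra $\su(5)$ has no fixed vector in $\p^c=\Lambda^4\C^8$, and $\so(8)$ has trivial centralizer in $\su(8)$. For $\h_1=\su(1,5)$ or $\so(1,8)$ we therefore get $\h'=0$ and $n(H)<10$. For $\h_1=\fsp(2,2)$ we get $\h^c=C_4\subset A_7$, contrary to Proposition \ref{centr}(1).

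In the other cases $\h_1^c$ is $B_3$, $D_4$ or $B_4$. Since $\h^c\not\subset A_7$, the list of maximal subalgebras shows that $\h_1^c$ has index one. Its centralizer is then $B_2+A_1$, $3A_1$ or $2A_1$, respectively. In the first two of these all factors have index one. Let $c$ be as in Proposition \ref{three}.

\begin{itemize}
\item If $\h_1=\so(3,6)$, then $c=0$, so $\h$ has no ideal $\fsl(2,\R)$. Thus $\h^c=B_4$ lies in a Levi subalgebra of type $D_5$, contrary to Proposition \ref{centr}(2).

\item If $\h_1=\so(4,4)$, then $c=1$. So $\h'$ is zero or a single $\fsl(2,\R)$ of index $2$. Thus $\h^c$ lies in a centralizer with root system $D_4+2A_1$, contrary to Proposition \ref{centr}(2).

\item If $\h_1=\so(1,6)$, then $n(H)\geq10$ forces $\h'=\so(2,3)+\fsl(2,\R)$. But $\so(2,3)$ is excluded by Proposition \ref{three}.

\item If $\h_1=\so(2,5)$, then $c=2$, so $\h'$ has no ideal $\so(1,4)$. Since $n(H)\geq10$, it has at least two ideals $\fsl(2,\R)$, each of index congruent to $1$ modulo $3$. Of two commuting subalgebras $A_1$ in $B_2+A_1$, one has index one.

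The centralizer in $\g$ of that $\fsl(2,\R)$ is a real form of $D_6$. The Killing form has signature $(32,32)$ on the complementary module $\C^2\otimes\C^{32}$. So this real form has $d=70-2-32=36$, and it is $\so(6,6)$. It contains $\so(2,5)$ and the second $\fsl(2,\R)$.

The spin module of $\so(2,5)$ is quaternionic and cannot occur in $\R^{12}$. So $\so(2,5)$ is embedded in the standard way, with centralizer $\so(1,4)$. Every $\fsl(2,\R)$ in $\so(1,4)$ has index $2$, a contradiction.
\end{itemize}

No admissible subgroup exists in any of the cases, and Theorem \ref{main} follows. \qed

\end{document}
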